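\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\tp}[1]{{}^{t}\!#1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title[Oddness of compatible systems]{Oddness of polarized compatible systems in arbitrary weight}
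\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a pure polarized compatible system of Galois representations is odd whenever the sum of its Hodge--Tate weights at some embedding is odd. We also prove that if one member of a conjugate self-dual compatible system is odd and has large residual image, then every member is odd. The dimension is arbitrary, the weights may be repeated, and the base field need not be CM. No automorphic forms are used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Our results}
The lifting and potential automorphy theorems of \cite{BLGGT,CEG} carry a sign condition at infinity, called oddness. This paper is about when that condition can be deduced rather than assumed.

Let $F/F^+$ be any quadratic extension of number fields for which there is a complex conjugation $c\in G_{F^+}\setminus G_F$, and fix such a $c$. The main example is a CM field, and then our results apply to each complex conjugation in turn. Let $r$ be an $n$-dimensional representation of $G_F$, and let $\mu$ be a character of $G_{F^+}$. We call $(r,\mu)$ \emph{conjugate self-dual} if there is an invertible matrix $A$ with
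\begin{equation}\label{eq:csd}
r(c\gamma c)=\mu(\gamma)\,A\,\tp{r(\gamma)}^{-1}A^{-1}\qquad(\gamma\in G_F).
\end{equation}
We call it \emph{polarized} if $A$ can be chosen with $\tp{A}=-\mu(c)A$, and a polarized pair is \emph{odd} if $\mu(c)=-1$. If $r$ is irreducible, then any solution of \eqref{eq:csd} is symmetric or alternating, and we accordingly call $r$ odd or even.

Oddness is automatic if $n$ is odd. For even $n$, Calegari, Emerton and Gee remark in the introduction to \cite{CEG} that they cannot pass oddness from one member of a compatible system to the others, and they give this as the reason for excluding even $n>2$ from their main theorem.

Hodge theory predicts much more. If $r$ comes from a pure motive, then the bilinear form defined by $A$ is nondegenerate on each Hodge piece. So $A$ should be alternating only when \emph{every Hodge--Tate weight has even multiplicity}. Our first theorem proves this for pure compatible systems whenever the sum of the weights is odd. (See Section~\ref{subsec:notation} for the terminology.)

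\begin{ithm}\label{thm:A}
Let $(\{r_\lambda\},\{\mu_\lambda\})$ be a polarized compatible system of representations of $G_F$, and suppose that $\{r_\lambda\}$ is pure. If the sum of the $\tau$-labelled Hodge--Tate weights is odd for some embedding $\tau$ of $F$, then the system is odd.
\end{ithm}

There is no hypothesis of regularity, of irreducibility, or on the image. If the weights lie in $\{0,1\}$, then Theorem~\ref{thm:A} gives the whole Hodge-theoretic prediction. If they are $0,1,\dots,n-1$, then it gives oddness whenever $4\nmid n$. Some condition on the weights is needed, since the sum of two copies of an odd pair also satisfies \eqref{eq:csd} with an alternating matrix.

In a polarized compatible system the sign is the same at every prime by definition. Our second theorem starts from conjugate self-duality alone, and compares the signs at different primes.

\begin{ithm}\label{thm:B}
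Let $(\{r_\lambda\},\{\mu_\lambda\})$ be a conjugate self-dual compatible system with coefficient field $M$. Suppose that the Zariski closure of the image of some $r_\lambda$ contains $\SL_n$. Then every $r_\lambda$ is irreducible, and either every $r_\lambda$ is odd, or the primes $\lambda$ for which $r_\lambda$ is odd have density zero. Every $r_\lambda$ is odd in each of the following cases.
\begin{enumerate}
\item For one prime $\lambda_0\nmid 6$, the representation $r_{\lambda_0}$ is odd and the image of $\rbar_{\lambda_0}$ contains $\SL_n(\mathcal O_M/\lambda_0)$.
\item The system is pure, and the sum of its $\tau$-labelled Hodge--Tate weights is odd for some $\tau$.
\end{enumerate}
\end{ithm}

These results are partial. They leave the prediction open when the weights have even sum but some odd multiplicity, as for $\{0,1,2,3\}$. They say nothing about a representation that is not known to lie in a compatible system. In particular they do not by themselves extend the main theorem of \cite{CEG}, where oddness is needed in order to place tensor factors in compatible systems. Nor do we address the conjecture of \cite{CEG} that all local components are globally realizable.

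\subsection{History and motivation}
Bella\"iche and Chenevier \cite{BC} proved oddness for the Galois representations attached to regular algebraic conjugate self-dual cusp forms; see also \cite{Pat}, which discusses the motivic explanation. In dimension two, Calegari \cite{Cal1,Cal2} proved oddness for large classes of regular representations, using the potential automorphy of the symmetric square. A variant of his argument is what handles $n=2$ in \cite{CEG}. Potential automorphy theorems without a conjugate self-duality hypothesis, such as those of \cite{Qian,Mat}, offer a route in higher dimension. All of these methods need distinct Hodge--Tate weights and a CM or totally real base field.

Our method is closer to the study of abstract compatible systems by Larsen and Pink \cite{LP} (see also \cite{HZ}), in which information passes between primes through rationality properties of Frobenius polynomials. We use two further old ideas.

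The first is that the square class of $\det(1+g)$ can be a character of $g$. This is the formula of Zassenhaus for the spinor norm \cite{Zas}. Square classes of such values of Frobenius polynomials of varieties are studied in \cite{EJ}.

The second is a folklore argument in rank two. For a pure compatible system over $\Q$ of odd weight, the trace of $c$ changes sign under complex conjugation of the coefficients. It therefore vanishes at any $\lambda$ fixed by that conjugation, and in rank two this forces $\det r_\lambda(c)=-1$. In our setting $c$ does not act on $r$, and has no trace. A Pfaffian takes its place.

\subsection{A sketch of the proofs}
Let $n$ be even. A polarization attaches a matrix $A_\sigma$ to each $\sigma\in G_{F^+}\setminus G_F$, and
\[
D(\sigma):=\det\bigl(1+\mu(\sigma)^{-1}r(\sigma^2)\bigr)=\Pf(A_\sigma-\tp{A_\sigma})^2/\det A_\sigma .
\]
At a Frobenius element, $D(\sigma)$ is an algebraic number independent of $\lambda$. The right hand side shows that its $\lambda$-adic square class is governed by a quadratic character, which we compute by class field theory from the weights of $\det r$. This produces global numbers which are local squares at almost every prime where the pair is polarized.

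For a pure system, we carry this out over a totally real field. If $\mu(c)=1$, then $D(c)=2^n$ is nonzero, and we may compare a Frobenius element with $c$ itself. When the sum of the weights is odd, the resulting number is negative at some real place. It is therefore not a square, and this proves Theorem~\ref{thm:A}.

For Theorem~\ref{thm:B}, we show that at an even prime the function $D$ belonging to the odd sign takes at least three square classes in every neighbourhood of $c$. This is incompatible with the constraints imposed by a positive density of odd primes. Each of the two hypotheses supplies such a set of primes.

\subsection{Notation, conventions, and background material}\label{subsec:notation}
We write $\delta$ for the quadratic character of $F/F^+$, and $\varepsilon$ for the cyclotomic character, which has Hodge--Tate weight $-1$. Frobenius elements are geometric, and $\Art$ sends uniformizers to Frobenius elements. Density means Dirichlet density. We write $\infty$ for the real place of $F^+$ determined by $c$.

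\subsubsection{Polarized representations}
Our definition of a polarized pair is that of \cite[Lem.~2.1.1]{CHT} and \cite{CEG}, written in terms of $c$; it does not depend on the choice of $c$. If $r$ is irreducible and $(r,\mu)$ is conjugate self-dual, then exactly one of $(r,\mu)$ and $(r,\mu\delta)$ is polarized, by Schur's lemma.

For any conjugate self-dual pair and any $\sigma\in G_{F^+}\setminus G_F$, we put
\[
g_\sigma=\mu(\sigma)^{-1}r(\sigma^2),\qquad D(\sigma)=\det(1+g_\sigma).
\]
Since $r^\sigma\cong r^\vee\otimes\mu$ and $\sigma$ commutes with $\sigma^2$, the matrices $g_\sigma$ and $g_\sigma^{-1}$ have the same characteristic polynomial.

If the pair is polarized, put $A_{\gamma c}=r(\gamma)A$ for $\gamma\in G_F$. Direct substitution in \eqref{eq:csd} gives
\begin{gather}
A_{\gamma\sigma}=r(\gamma)A_\sigma,\qquad g_\sigma=-A_\sigma\,\tp{A_\sigma}^{-1},\label{eq:A}\\
r(\sigma\gamma\sigma^{-1})=\mu(\gamma)A_\sigma\,\tp{r(\gamma)}^{-1}A_\sigma^{-1}.\label{eq:conj}
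\end{gather}

\subsubsection{Compatible systems}
By a compatible system we mean a weakly compatible system in the sense of \cite[\S5.1]{BLGGT}. Thus we have a number field $M\subset\Qbar$ and, for each prime $\lambda$ of $M$, a continuous semisimple representation $r_\lambda:G_F\to\GL_n(\Mbar_\lambda)$. Write $l$ for the residue characteristic of $\lambda$. There is a finite set $S$ of places with the following properties.
\begin{itemize}
\item Outside $S$ and $l$, the representation $r_\lambda$ is unramified, and its Frobenius polynomials lie in $M[T]$ and are independent of $\lambda$.
\item At places above $l$ it is de Rham, and crystalline outside $S$. Its multisets $H_\tau$ of Hodge--Tate weights, for $\tau:F\to\Qbar$, are independent of $\lambda$ and depend only on the $\Gal(\Qbar/M)$-orbit of $\tau$.
\end{itemize}
We take $S$ to be a set of finite places of $F^+$, containing those that ramify in $F$. We always take $\{\mu_\lambda\}$ to be a compatible system of characters of $G_{F^+}$ with the same $M$ and $S$. The pair of systems is conjugate self-dual, or polarized, if every $(r_\lambda,\mu_\lambda)$ is. By the Chebotarev density theorem, $\tr r_\lambda$ and $\mu_\lambda$ take values in $M_\lambda$.

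The system is \emph{pure} of weight $w$ if the Frobenius eigenvalues at each place of norm $q$ outside $S$ have all their complex absolute values equal to $q^{w/2}$, and $H_{\iota\tau}=w-H_\tau$ for every complex conjugation $\iota$ of $\Qbar$. A pure system can be defined over a CM field \cite[\S1]{PT}. Whenever we use purity we take $M$ to be an imaginary CM field, with complex conjugation $x\mapsto\overline{x}$ and real subfield $M^+$.

Since $F^+$ has a real place, $\mu_\lambda\varepsilon^{w}$ has finite order for some integer $w$. If the system is conjugate self-dual and pure, then this $w$ is its weight. Put $\chi_\lambda=\det r_\lambda$, and let $h_\tau$ be the sum of the elements of $H_\tau$. Conjugate self-duality gives
\begin{equation}\label{eq:det}
\chi_\lambda(c\gamma c)=\chi_\lambda(\gamma)^{-1}\mu_\lambda(\gamma)^n,\qquad h_\tau+h_{\tau c}=nw .
\end{equation}

A function $a:\Hom(F,\Qbar)\to\Z$ which is invariant under $\Gal(\Qbar/L)$, for a number field $L$, defines a morphism of tori $y\mapsto y^a=\prod_\tau\tau(y)^{a_\tau}$. It maps $F^\times$ to $L^\times$, and $(F\otimes\Q_l)^\times$ to $(L\otimes\Q_l)^\times$. We use the same notation for $F^+$. If $l$ lies below no place of $S$, then $\chi_\lambda$ is crystalline, so that
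\begin{equation}\label{eq:inertia}
\chi_\lambda(\Art y)=y^{-h},\qquad \varepsilon(\Art y)=N_{F/\Q}(y)\qquad\bigl(y\in(\mathcal O_F\otimes\Z_l)^\times\bigr).
\end{equation}

If $n$ is even, then $h_\tau\equiv h_{\tau c}\pmod 2$ by \eqref{eq:det}. We let $\Sigma$ be the set of embeddings $F^+\to\Qbar$ whose extensions $\tau$ to $F$ have $h_\tau$ odd, and we write $\varpi^\Sigma=\prod_{\tau\in\Sigma}\tau(\varpi)$. The set $\Sigma$ is stable under $\Gal(\Qbar/M)$, and under $\Gal(\Qbar/M^+)$ in the pure case.

We need one result on monodromy groups.

\begin{lem}\label{lem:monodromy}
If the Zariski closure of the image of one member of a compatible system contains $\SL_n$, then the same is true of every member.
\end{lem}
\begin{proof}
By \cite[Thm.~3.19, Rem.~3.22]{Hui}, the rank of the derived group of the identity component of the Zariski closure is independent of $\lambda$. The only connected semisimple subgroup of $\GL_n$ of rank $n-1$ is $\SL_n$.
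\end{proof}

An invertible alternating matrix has even size, so both theorems are now clear for odd $n$. \emph{From now on $n=2m$ is even, and $(\{r_\lambda\},\{\mu_\lambda\})$ is a conjugate self-dual compatible system.} The symbol $M'$ denotes $M$ in general; if the system is pure, it may denote either $M$ or $M^+$. We write $M'_\lambda$ for the closure of $M'$ in $M_\lambda$.

\section{Pfaffians}

\subsection{A product formula}
A single Pfaffian depends on a basis, but a suitable product of two can be written in terms of traces. This is what lets us control fields of definition.

\begin{lem}\label{lem:pf}
There is a polynomial $\Phi\in\Q[T_1,\dots,T_m]$, homogeneous of weight $m$ when $T_j$ has weight $j$, such that
\[
\Pf(Y)\Pf(Z)=\Phi\bigl(\tr(YZ),\dots,\tr((YZ)^m)\bigr)
\]
for all alternating $n\times n$ matrices $Y,Z$ over a field of characteristic zero.
\end{lem}
\begin{proof}
It suffices to treat invertible $Z$. The polynomial
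\[
P(T)=\Pf(TZ^{-1}-Y)/\Pf(Z^{-1})
\]
is monic of degree $m$, and $P(T)^2=\det(T-YZ)$. So the $j$th power sum of its roots is $\frac12\tr((YZ)^j)$. Since $\Pf(Z^{-1})=(-1)^m\Pf(Z)^{-1}$, we have $P(0)=\Pf(Y)\Pf(Z)$. Now apply Newton's identities.
\end{proof}

Let $(r,\mu)$ be a polarized pair. For $\sigma,\sigma'\in G_{F^+}\setminus G_F$, put $\gamma=\sigma'\sigma^{-1}$, and
\[
X(\sigma',\sigma)=(1+g_{\sigma'}^{-1})\,r(\gamma)\,(1+g_\sigma),\qquad f(\sigma',\sigma)=\Phi(\tr X,\dots,\tr X^m),
\]
where $X=X(\sigma',\sigma)$. Then $f(\sigma',\sigma)$ is a polynomial over $\Q$ in values of $\tr r$ and $\mu$.

\begin{lem}\label{lem:f}
We have $D(\sigma)=\Pf(A_\sigma-\tp{A_\sigma})^2/\det A_\sigma$, and
\[
f(\sigma',\sigma)f(\sigma,\sigma')=D(\sigma)D(\sigma'),\qquad f(\sigma',\sigma)=\det r(\gamma)\cdot f(\sigma,\sigma').
\]
\end{lem}
\begin{proof}
Put $Y_\sigma=A_\sigma-\tp{A_\sigma}$. By \eqref{eq:A},
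\[
(1+g_\sigma^{-1})A_\sigma=Y_\sigma,\qquad A_\sigma^{-1}(1+g_\sigma)=-A_\sigma^{-1}Y_\sigma\,\tp{A_\sigma}^{-1}.
\]
Taking determinants gives the formula for $D(\sigma)$. Since $r(\gamma)=A_{\sigma'}A_\sigma^{-1}$, the matrix $X(\sigma',\sigma)$ is the product of the alternating matrices $Y_{\sigma'}$ and $-A_\sigma^{-1}Y_\sigma\,\tp{A_\sigma}^{-1}$. By Lemma~\ref{lem:pf},
\[
f(\sigma',\sigma)=(-1)^m\Pf(Y_{\sigma'})\Pf(Y_\sigma)/\det A_\sigma .
\]
Both remaining identities follow.
\end{proof}

\subsection{The quadratic character}

\begin{prop}\label{prop:eta}
Suppose that $(r_\lambda,\mu_\lambda)$ is polarized, and that $l$ lies below no place of $S$. Put $K=M'_\lambda$. Then there is a continuous character $\eta:G_F\to K^\times/K^{\times2}$ with the following properties.
\begin{enumerate}
\item It is unramified outside $S$ and $l$, and $\eta(c\gamma c)=\eta(\gamma)$.
\item For $\sigma,\sigma'\notin G_F$, the product $D(\sigma)D(\sigma')$ lies in $K$. If it is nonzero, then its class is $\eta(\sigma'\sigma^{-1})$.
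\item For $y\in(\mathcal O_F\otimes\Z_l)^\times$, the class of $(N_{F/F^+}y)^\Sigma$ is $\eta(\Art y)$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $M'=M$, and let $\eta$ be $\chi_\lambda$ modulo squares. Then (1) follows from \eqref{eq:det}. By Lemma~\ref{lem:f} we have $f(\sigma',\sigma)^2=\chi_\lambda(\gamma)D(\sigma)D(\sigma')$, with $f(\sigma',\sigma)\in M_\lambda$, and this gives (2). Let $h'_\tau\in\{0,1\}$ be the parity of $h_\tau$. Then $y^{h'}=(N_{F/F^+}y)^\Sigma$, and $(h+h')/2$ is an integer-valued function invariant under $\Gal(\Qbar/M)$. So (3) follows from \eqref{eq:inertia}.

Now suppose that the system is pure and that $M'=M^+$. Put $R=M\otimes_{M^+}K$. This is a quadratic \'etale $K$-algebra, with involution $x\mapsto\overline x$. The members of the system at $\lambda$ and $\overline\lambda$ together give an $R$-valued trace function $t$, and $R^\times$-valued characters $\chi$ and $\mu$. Purity and the Chebotarev density theorem give
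\begin{equation}\label{eq:pure}
\overline{t(\gamma)}=\varepsilon(\gamma)^{-w}t(\gamma^{-1}),\qquad \chi\overline\chi=\varepsilon^{-nw},\qquad\mu\overline\mu=\varepsilon^{-2w}.
\end{equation}
In particular the pair at $\overline\lambda$ is identified with $(r_\lambda^\vee\varepsilon^{-w},\mu_\lambda^{-1}\varepsilon^{-2w})$, which is polarized by $\tp{A}^{-1}$. So the last two identities of Lemma~\ref{lem:f} hold in $R$.

Regard $g_\sigma=\mu(\sigma)^{-1}[\sigma^2]$ and $X(\sigma',\sigma)$ as elements of the group ring $R[G_F]$. This ring has an anti-involution
\[
(a[\gamma])^*=\overline a\,\varepsilon(\gamma)^{-w}[\gamma^{-1}].
\]
By \eqref{eq:pure} we have $t(x^*)=\overline{t(x)}$ and $g_\sigma^*=g_\sigma^{-1}$. Hence, with $\gamma=\sigma'\sigma^{-1}$, we have $X(\sigma',\sigma)^*=\varepsilon(\gamma)^{-w}X(\sigma,\sigma')$. Since $\Phi$ has weight $m$, it follows that
\[
\overline{f(\sigma',\sigma)}=\varepsilon(\gamma)^{-mw}f(\sigma,\sigma').
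\]
Put $f=f(\sigma',\sigma)$ and $\psi=\chi\varepsilon^{mw}$. The character $\psi$ takes values in the group $R^1$ of elements of norm one, and Lemma~\ref{lem:f} becomes
\begin{equation}\label{eq:h90}
f=\psi(\gamma)\overline f,\qquad D(\sigma)D(\sigma')=\varepsilon(\gamma)^{mw}f\overline f .
\end{equation}

By Hilbert's Theorem 90 there is a continuous homomorphism $\sn:R^1\to K^\times/K^{\times2}$ sending $z/\overline z$ to $z\overline z$. Define
\[
\eta=\sn(\psi)\,\varepsilon^{mw}.
\]
Then (2) follows from \eqref{eq:h90}. By \eqref{eq:det}, $\psi(c\gamma c)\psi(\gamma)=(\mu\varepsilon^w)(\gamma)^n$. This is a square in $R^1$, and (1) follows.

For (3), put $e_\tau=h_\tau-mw$, so that $\psi(\Art y)=y^{-e}$. We have $e_{\iota\tau}=-e_\tau$ by purity, and $e_{\tau c}=-e_\tau$ by \eqref{eq:det}. Put $z=y^{\max(-e,0)}\in R^\times$. Then $\overline z=y^{\max(e,0)}$, so that $z/\overline z=\psi(\Art y)$. Therefore $\eta(\Art y)$ is the class of $y^{|e|+mw}$. The function $|e|+mw$ is invariant under $\Gal(\Qbar/M^+)$ and is congruent to $h$ modulo $2$. So this is also the class of $y^{h'}=(N_{F/F^+}y)^\Sigma$.
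\end{proof}

\section{Reciprocity}

\subsection{Global numbers which are local squares}
For a finite place $v\notin S$ of $F^+$ which is inert in $F$, we write $\sigma_v\in G_{F^+}\setminus G_F$ for any lift of Frobenius at $v$. These elements are dense in $G_{F^+}\setminus G_F$, even after discarding a set of places of density zero. Since $\sigma_v^2$ is a Frobenius element for $F$, there is a number $D_v\in M$ which equals $D(\sigma_v)$ for every $\lambda$ with $v\nmid l$. We also put $\sigma_\infty=c$ and $D_\infty=(1+\mu(c))^n$.

We call a triple $(v,v',\varpi)$ \emph{admissible} if $v$ is a finite place as above, $\varpi\in(F^+)^\times$ is a square in $F^+_u$ for every $u\in S$, and one of the following holds.
\begin{itemize}
\item The place $v'\ne v$ is another finite place as above, $(\varpi)=v/v'$, and $\varpi$ is totally positive.
\item We have $v'=\infty$ and $(\varpi)=v$, and $\varpi$ is negative at $\infty$ and positive at all other real places.
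\end{itemize}

\begin{lem}\label{lem:ray}
For each $N\ge1$ there is an open normal subgroup $U_N$ of $G_{F^+}$, with abelian quotient and contained in $G_F$, having the following property. Suppose that $v\neq v'$, that $v$ is finite, that neither place divides $N$, and that $\sigma_v\sigma_{v'}^{-1}\in U_N$. Then there is an admissible triple $(v,v',\varpi)$ in which $\varpi$ is a square in $F^+\otimes\Q_l$ for all $l\mid N$.
\end{lem}
\begin{proof}
Choose a modulus $\mathfrak m$, supported on $S$ and the places dividing $N$, such that elements congruent to $1$ modulo $\mathfrak m$ are squares at all of these places. Let $U_N$ correspond to the narrow ray class field modulo $\mathfrak m$, which contains $F$. The class of $c$ in the ray class group is that of the principal ideals with a generator congruent to $1$ modulo $\mathfrak m$ and negative only at $\infty$. The lemma is now Artin reciprocity.
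\end{proof}

\begin{prop}\label{prop:square}
Let $(v,v',\varpi)$ be admissible. Then $x=D_vD_{v'}\varpi^\Sigma$ lies in $M'$. It is a square in $M'_\lambda$ for all but finitely many of the primes $\lambda$ at which $(r_\lambda,\mu_\lambda)$ is polarized. If the system is pure and $D_v\ne0$, then $D_v$ is totally positive.
\end{prop}
\begin{proof}
In the pure case the eigenvalues of $g_{\sigma_v}$ have absolute value one in every complex embedding. They are stable under inversion, and hence under complex conjugation. So $D_v$ is totally real and totally nonnegative. This proves the first and last assertions.

For the second we may assume that $x\ne0$. Let $\lambda$ be a prime at which the pair is polarized, with $l$ below no place of $S\cup\{v,v'\}$, and take $\eta$ as in Proposition~\ref{prop:eta}. By part (1) of that result, $\eta$ extends to a character of $G_{F^+}=G_F\rtimes\langle c\rangle$ which is trivial on $c$. The extension is still unramified outside $S$ and $l$, because $F/F^+$ is unramified outside $S$.

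Apply the reciprocity law to $\eta$ and the principal id\`ele $\varpi$. The places in $S$ contribute nothing, since $\varpi$ is a square there and $\eta^2=1$. The only other places that can contribute are $v$, $v'$ and those above $l$. As $F/F^+$ is unramified above $l$, we can write $\varpi=N_{F/F^+}y$ with $y\in(\mathcal O_F\otimes\Z_l)^\times$. We obtain
\[
\eta(\sigma_v)\,\eta(\sigma_{v'})\,\eta(\Art y)=1 .
\]
By parts (2) and (3) of Proposition~\ref{prop:eta}, the left hand side is the class of $x$.
\end{proof}

\subsection{Automatic oddness}
The following result implies Theorem~\ref{thm:A}.

\begin{prop}\label{prop:half}
Suppose that the system is pure, that $\Sigma\ne\emptyset$, and that $\mu_\lambda(c)=1$. Then the primes of $M^+$ lying below some $\lambda$ at which $(r_\lambda,\mu_\lambda)$ is polarized have upper density at most $1/2$.
\end{prop}
\begin{proof}
For any one prime $\lambda$, the function $D$ is continuous and $D(c)=2^n$. We may therefore choose $v$ with $\sigma_v\in U_1c$ and $D_v\neq0$. Lemma~\ref{lem:ray} gives an admissible triple $(v,\infty,\varpi)$. By Proposition~\ref{prop:square}, it suffices to show that $x=2^nD_v\varpi^\Sigma$ is not a square in $M^+$.

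Choose $\tau\in\Sigma$, and choose $j:\Qbar\to\C$ such that $j\tau$ is the real embedding $\infty$. Since $\Sigma$ is stable under $\Gal(\Qbar/M^+)$, the set $j\Sigma$ is stable under complex conjugation. In the product $j(\varpi^\Sigma)$, the non-real embeddings therefore contribute a positive number. The real embeddings contribute positive factors, except for $\infty$, which occurs once and contributes a negative factor. Since $D_v$ is totally positive, we have $j(x)<0$, as required.
\end{proof}

\section{Changing the prime}

Throughout this section we assume that the Zariski closure of the image of one $r_\lambda$ contains $\SL_n$. By Lemma~\ref{lem:monodromy} this holds for all $\lambda$, so every $r_\lambda$ is irreducible. We call $\lambda$ odd or even according as $r_\lambda$ is.

Replacing $\mu_\lambda$ by $\mu_\lambda\delta$ if necessary, we assume that $\mu_\lambda(c)=-1$. Then $\lambda$ is odd if and only if $(r_\lambda,\mu_\lambda)$ is polarized, and even if and only if $(r_\lambda,\mu_\lambda\delta)$ is polarized. We keep the notation $g_\sigma$, $D$ and $D_v$ for the pair $(r_\lambda,\mu_\lambda)$. The corresponding function for $(r_\lambda,\mu_\lambda\delta)$ is $D^-(\sigma)=\det(1-g_\sigma)$.

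Let $E\subset M$ be the field generated by the numbers $D_v$. After enlarging $S$, we may assume that discarding finitely many more places $v$ does not change $E$. Then, for every $\lambda$, the closure $E_\lambda$ of $E$ in $M_\lambda$ is the closed subfield generated by the values of the $\lambda$-adic function $D$.

\subsection{Square classes near complex conjugation}
Fix any prime $\lambda$. The image $\Gamma$ of $G_F$ in $\PGL_n(\Mbar_\lambda)$ is a compact $l$-adic Lie group. Its Lie algebra is a finite-dimensional $\Q_l$-subalgebra $\h$ of $\fsl_n(\Mbar_\lambda)$. Let $A$ and $A_\sigma$ belong to whichever of the two pairs is polarized. By \eqref{eq:A}, $g_\sigma$ depends on $A_\sigma$ only up to scalars.

\begin{lem}\label{lem:oddprime}
If $\lambda$ is odd, then there is an open subgroup $U$ of $G_F$ such that the nonzero values of $D$ on $Uc$ all have the same class in $E_\lambda^\times/E_\lambda^{\times2}$.
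\end{lem}
\begin{proof}
Choose a small lattice $\h_0\subset\h$ such that $\exp(\h_0)$ is an open subgroup of $\Gamma$, and let $U$ be its preimage. If $\gamma\in U$ has image $e^X$, then Lemma~\ref{lem:f} gives $D(\gamma c)=\phi(X)^2$, where
\[
\phi(X)=\Pf\bigl(e^XA-\tp{(e^XA)}\bigr)/\sqrt{\det A}.
\]
On $\h_0\cong\Z_l^d$, the function $\phi$ is a convergent power series with coefficients in a finite Galois extension of $E_\lambda$. Let $s$ lie in the Galois group of this extension. Since $\phi^2$ takes values in $E_\lambda$, the series $(s\phi-\phi)(s\phi+\phi)$ vanishes on $\Z_l^d$, and is therefore zero. Thus $s\phi=\pm\phi$, with a sign independent of $X$. So the ratio of any two nonzero values of $\phi$ lies in $E_\lambda$.
\end{proof}

To treat even primes we need to know the field over which $\h$ is defined.

\begin{lem}\label{lem:form}
There is a finite extension $k\subset\Mbar_\lambda$ of $\Q_l$ such that $\h$ is a $k$-form of $\fsl_n(\Mbar_\lambda)$. Moreover, $E_\lambda\subset k$.
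\end{lem}
\begin{proof}
The group $\Gamma$ is Zariski dense, so $\h\neq0$, and the $\Mbar_\lambda$-span of $\h$ is all of $\fsl_n$. Every nonzero ideal of $\h$ then spans an ideal of $\fsl_n$, and so spans $\fsl_n$. Thus no two nonzero ideals of $\h$ commute, whether or not they are distinct, and $\h$ is simple. Let $k$ be its centroid. Then $\h\otimes_{\Q_l}\Mbar_\lambda$ is a product of simple Lie algebras indexed by the embeddings of $k$. Its surjection onto $\fsl_n$ identifies one factor with $\fsl_n$, and we embed $k$ accordingly.

For an invertible matrix $B$, write $\theta_B(X)=-B\,\tp{X}B^{-1}$. This automorphism of $\fsl_n$ determines $B$ up to scalars. By \eqref{eq:conj}, $\theta_{A_\sigma}$ preserves $\h$.

Let $s\in\Gal(\Mbar_\lambda/k)$. It acts semilinearly on $\fsl_n$ in two ways, through the form $\h$ and on matrix entries. The first action commutes with $\theta_{A_\sigma}$, and the two differ by an automorphism of $\fsl_n$. So $\theta_{s(A_\sigma)}$ is conjugate to $\theta_{A_\sigma}$ by an automorphism of $\fsl_n$. It follows that $s(A_\sigma)$ is a scalar multiple of $BA_\sigma\,\tp{B}$ or of $B\,\tp{A_\sigma}^{-1}\,\tp{B}$, for some $B$. Neither operation changes the characteristic polynomial of $A_\sigma\,\tp{A_\sigma}^{-1}$. Hence $D(\sigma)\in k$ for every $\sigma$, and $E_\lambda\subset k$.
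\end{proof}

\begin{lem}\label{lem:evenprime}
If $\lambda$ is even, then for every open subgroup $U$ of $G_F$, the nonzero values of $D$ on $Uc$ represent at least three classes in $E_\lambda^\times/E_\lambda^{\times2}$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:form}, it suffices to find values in three classes of $k^\times/k^{\times2}$. The matrix $A$ is alternating, so the fixed space $\h'$ of $\theta_A$ in $\h$ is a $k$-form of $\mathfrak{sp}_n$.

Let $X\in\h'$ be invertible. For large $i$ there is an element $\gamma_i\in U$ with projective image $\exp(l^iX)$. Applying \eqref{eq:A} to the polarized pair $(r_\lambda,\mu_\lambda\delta)$, we find that $-g_{\gamma_ic}=\exp(2l^iX)$. Therefore
\[
(2l^i)^{-n}D(\gamma_ic)\longrightarrow\det X\qquad(i\to\infty).
\]
Since $n$ is even, $D(\gamma_ic)$ has the square class of $\det X$ for large $i$.

By the classification of simple groups of type $C$ over local fields \cite[\S\S2.3, 6.5]{PR}, $\h'$ is the Lie algebra of the unitary group of a nondegenerate hermitian form in $m$ variables over a quaternion algebra $\mathcal B/k$, possibly split. Diagonalize the form. Then $\h'$ contains the diagonal matrices whose entries $X_1,\dots,X_m$ are pure quaternions, and on these $\det X=\prod_j\mathrm{Nrd}(X_j)$. The reduced norm on pure quaternions is a nondegenerate ternary quadratic form over $k$, so it represents all square classes with at most one exception. There are at least four square classes, and varying $X_1$ proves the lemma.
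\end{proof}

\subsection{From a positive density of primes to all primes}

\begin{prop}\label{prop:all}
Suppose that the primes of $M'$ lying below some odd $\lambda$ have positive upper density. Then every $\lambda$ is odd.
\end{prop}
\begin{proof}
Suppose that there is an even prime. By Lemma~\ref{lem:evenprime}, there is then a finite place $v_0$ with $D_{v_0}\neq0$. Let $\mathcal X$ be the set of nonzero numbers $D_vD_{v'}\varpi^\Sigma$, as $(v,v',\varpi)$ runs over the admissible triples.

The set $\mathcal X$ generates a finite subgroup of $M'^\times/M'^{\times2}$. Indeed, if $i$ of its elements are independent modulo squares, then they are simultaneously local squares on a set of primes of density $2^{-i}$. By Proposition~\ref{prop:square} and our hypothesis, this bounds $i$.

We claim that $\Sigma$ is stable under $\Gal(\Qbar/E)$. Let $L/\Q$ be a finite Galois extension containing $M$ and the images of all embeddings of $F$, and let $s\in\Gal(L/E)$. For $x=D_vD_{v_0}\varpi^\Sigma\in\mathcal X$, the ratio
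\[
s(x)/x=\varpi^{s\Sigma}/\varpi^\Sigma
\]
lies in a finite set of square classes of $L$. It therefore has even valuation outside a finite set of primes independent of $x$.

By Lemma~\ref{lem:ray} and the Chebotarev density theorem, we can find such an $x$ with $v$ of degree one and of arbitrarily large residue characteristic. Suppose that $\tau$ lies in exactly one of $\Sigma$ and $s\Sigma$, and choose a prime $\mathfrak V$ of $L$ above $\tau(v)$. Since $F^+_v$ has degree one, $\tau$ is the only embedding under which $\mathfrak V$ lies above $v$. When the residue characteristic is large, $\mathfrak V$ is unramified and prime to the norm of $v_0$. So $s(x)/x$ has valuation $\pm1$ at $\mathfrak V$. This contradiction proves the claim.

It follows that $\mathcal X\subset E^\times$. The kernel of $E^\times/E^{\times2}\to M^\times/M^{\times2}$ is finite, so $\mathcal X$ generates a finite subgroup $\Delta$ of $E^\times/E^{\times2}$. It also follows that if $\varpi$ is a square in $F^+\otimes\Q_l$, then $\varpi^\Sigma$ is a square in $E\otimes\Q_l$.

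Let $\lambda$ be any even prime. By Lemma~\ref{lem:evenprime} and the density of Frobenius elements, there are places $v_1,v_2,v_3\nmid l$ with $\sigma_{v_i}\in U_lc$, for which the $D_{v_i}$ are nonzero and lie in distinct square classes of $E_\lambda$. Apply Lemma~\ref{lem:ray} to $(v_2,v_1)$ and $(v_3,v_1)$. We see that the image of $\Delta$ in $E_\lambda^\times/E_\lambda^{\times2}$ has at least three elements. But for all but finitely many $\lambda$, the prime $l$ is odd and this image consists of classes of units, so has at most two elements. Thus only finitely many primes are even.

We can therefore choose odd primes $\lambda_1,\dots,\lambda_j$ such that the map
\[
\Delta\longrightarrow\prod_i E_{\lambda_i}^\times/E_{\lambda_i}^{\times2}
\]
is injective. Fix an even prime $\lambda$, and let $N$ be the product of the residue characteristics of $\lambda,\lambda_1,\dots,\lambda_j$. Choose an open subgroup $U\subset U_N$ for which Lemma~\ref{lem:oddprime} holds at every $\lambda_i$. By Lemma~\ref{lem:evenprime}, there are finite places $v,v'\nmid N$ with $\sigma_v,\sigma_{v'}\in Uc$, such that $D_vD_{v'}$ is not a square in $E_\lambda$.

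Take $\varpi$ from Lemma~\ref{lem:ray}, and put $x=D_vD_{v'}\varpi^\Sigma\in\mathcal X$. Then $x$ is a square in every $E_{\lambda_i}$, and hence in $E$. But it is not a square in $E_\lambda$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Irreducibility follows from Lemma~\ref{lem:monodromy}, and the dichotomy is Proposition~\ref{prop:all} with $M'=M$.

In case (2), apply Proposition~\ref{prop:half} to the pairs $(r_\lambda,\mu_\lambda\delta)$. The primes of $M^+$ below even primes have upper density at most $1/2$, so Proposition~\ref{prop:all} applies with $M'=M^+$.

In case (1), put $\kappa=\mathcal O_M/\lambda_0$, and let $p\ge5$ be its characteristic. Choose an integral model of $r=r_{\lambda_0}$ with $\rbar(G_F)\supset\SL_n(\kappa)$. The traces of $\rbar$ lie in $\kappa$, and $\SL_n(\kappa)$ spans $M_n(\kappa)$, so $\rbar$ takes values in $\GL_n(\kappa)$. Scale $A$ to be integral with nonzero reduction $\overline A$. By \eqref{eq:csd}, $\overline A$ intertwines two absolutely irreducible representations defined over $\kappa$. After a further scaling we therefore have $\overline A\in\GL_n(\kappa)$. Put $a=\det\overline A$.

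The sum over $y\in\kappa$ of the quadratic character of $4-y^2/a$ is $\pm1$. At most two terms vanish and $\#\kappa\ge5$, so we can choose $y$ for which $4-y^2/a$ is not a square. Put
\[
B=\begin{pmatrix}1&y\\0&a\end{pmatrix}\oplus1_{n-2}.
\]
The group $\SL_n(\kappa)$ is perfect, so there is an element $\gamma$ of the commutator subgroup of $G_F$ with $\rbar(\gamma)\overline A=B$. By \eqref{eq:A}, the reduction of $D^-(\gamma c)$ is
\[
\det(B+\tp{B})/\det B=2^{n-2}(4-y^2/a).
\]
So $D^-(\gamma c)$ is not a square in $M_{\lambda_0}$.

Since $G_{F^+}/U_p$ is abelian, we have $\gamma\in U_p$. Choose $v\nmid p$ with $\sigma_v$ so close to $\gamma c$ that $\sigma_v\in U_pc$ and $D^-_v$ is not a square in $M_{\lambda_0}$. Lemma~\ref{lem:ray} gives an admissible triple $(v,\infty,\varpi)$ for which $\varpi^\Sigma$ is a square in $M_{\lambda_0}$. As $D^-_\infty=2^n$, the number $D_v^-D_\infty^-\varpi^\Sigma$ is not a square in $M$.

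By Proposition~\ref{prop:square}, applied to the pairs $(r_\lambda,\mu_\lambda\delta)$, this number is a square in $M_\lambda$ for all but finitely many even $\lambda$. The even primes therefore have upper density at most $1/2$, and Proposition~\ref{prop:all} shows that every prime is odd.
\end{proof}

\begin{thebibliography}{BLGGT14}

\bibitem[BLGGT14]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem[BC11]{BC} J.~Bella\"iche and G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. \textbf{147} (2011).

\bibitem[Cal11]{Cal1} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture}, Invent. Math. \textbf{185} (2011).

\bibitem[Cal12]{Cal2} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture. II}, J. Amer. Math. Soc. \textbf{25} (2012).

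\bibitem[CEG18]{CEG} F.~Calegari, M.~Emerton, and T.~Gee, \emph{Globally realizable components of local deformation rings}, arXiv:1807.03529.

\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris, and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem[EJ15]{EJ} A.-S.~Elsenhans and J.~Jahnel, \emph{On the characteristic polynomial of the Frobenius on \'etale cohomology}, Duke Math. J. \textbf{164} (2015).

\bibitem[Hui13]{Hui} C.~Y.~Hui, \emph{Monodromy of Galois representations and equal-rank subalgebra equivalence}, Math. Res. Lett. \textbf{20} (2013).

\bibitem[HZ24]{HZ} J.~Huryn and Y.~Zhang, \emph{Transport of Zariski density in compatible collections of $G$-representations}, arXiv:2411.08259.

\bibitem[LP92]{LP} M.~Larsen and R.~Pink, \emph{On $l$-independence of algebraic monodromy groups in compatible systems of representations}, Invent. Math. \textbf{107} (1992).

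\bibitem[Mat23]{Mat} K.~Matsumoto, \emph{On the potential automorphy and the local-global compatibility for the monodromy operators at $p\ne l$ over CM fields}, arXiv:2312.01551.

\bibitem[Pat15]{Pat} S.~Patrikis, \emph{On the sign of regular algebraic polarizable automorphic representations}, Math. Ann. \textbf{362} (2015).

\bibitem[PT15]{PT} S.~Patrikis and R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. \textbf{151} (2015).

\bibitem[PR94]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Qia23]{Qian} L.~Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. \textbf{231} (2023).

\bibitem[Zas62]{Zas} H.~Zassenhaus, \emph{On the spinor norm}, Arch. Math. \textbf{13} (1962).

\end{thebibliography}

\end{document}
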